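\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\logit}{\operatorname{logit}}

\begin{document}
\title{Exact asymptotics in large deviations for triangle counts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Erd\H{o}s-R\'enyi random graph, upper tail, precise large deviations, cluster expansion}

\begin{abstract}
This paper determines the upper tail probability for the number of triangles in $G(n,p)$ up to a factor $1+o(1)$, when $n^{-1+\gamma}\le p\ll1$. Earlier results give the asymptotics of its logarithm. A thin set of thresholds has to be excluded when $p$ lies between the orders $n^{-1/2}$ and $n^{-1/3}$. In that range the formula reveals a new phase transition.
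\end{abstract}

\maketitle

\section{Introduction}
Let $T$ be the number of triangles in the Erd\H{o}s-R\'enyi graph $G(n,p)$. Fix $\delta>0$ and put
\[
t:=(1+\delta)\ee(T),\qquad L:=\log(1/p).
\]
Estimating $\pp(T\ge t)$ is the basic case of the upper tail problem surveyed in \cite{JR}. Kim and Vu \cite{KV} and Janson, Oleszkiewicz and Ruci\'nski \cite{JOR} found the logarithm of this probability up to a factor of order $L$. The gap was closed by Chatterjee \cite{C} and, independently, by DeMarco and Kahn \cite{DK}. Chatterjee's theorem states that $\pp(T\ge t)\le e^{-C(\delta)n^2p^2L}$ when $p$ lies between a large multiple of $n^{-1}\log n$ and a small constant.

The constant in the exponent came next. The theory of Chatterjee and Dembo \cite{CD}, extended in \cite{E,CoD,A}, reduced it to a variational problem, which Lubetzky and Zhao \cite{LZ} solved. Harel, Mousset and Samotij \cite{HMS} then found the constant for all $n^{-1}\log n\ll p\ll1$. They also showed that the extra triangles come from a clique on about $np$ vertices, or from a `hub' of about $np^2$ vertices joined to almost everything. Later work treats other subgraphs \cite{BB,CHMS}. These results leave a factor $\exp(o(n^2p^2L))$ undetermined. Asymptotics for the probability itself have been obtained for much smaller deviations at fixed $p$ \cite{FMN}, and for parts of the lower tail \cite{SW,MNPS,JPP,LPY}.

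The theorem below removes the undetermined factor. Its statement needs some definitions. A \emph{pattern} on the vertex set $V$ consists of disjoint sets $A$ (the hub) and $K$ (the clique). If $K=\emptyset$, one vertex $a^*\in A$ may be marked, and then a nonempty set $N\subseteq V\setminus A$ is also specified. The pairs $a^*y$ with $y\notin A$ are \emph{frozen}. The other pairs that meet $A$ or lie inside $K$ are \emph{core} pairs, and all remaining pairs are \emph{plain}. The \emph{type} of the pattern is $\pi=(s,d,k)$, where $s$ is the number of unmarked vertices in $A$, $d=|N|$ (zero if nothing is marked) and $k=|K|$. Let $\nu_\pi$ be the number of patterns of type $\pi$.

Fix a small $\alpha>0$. A type is \emph{admissible} if $|A|\le np^2/\alpha$ and one of the following holds. In each case we attach to it two intervals $J^\circ\subset J$.
\begin{itemize}
\item $k=0$, and either $d=0$ or $\alpha n\le d\le(1-\alpha)n$. Here $J=[1+\alpha,1/\alpha]\,L/(np)$ and $J^\circ=[1+1.5\alpha,1/(1.5\alpha)]\,L/(np)$.
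\item $\alpha np\le k\le np/\alpha$, and $k\le1.6np$ if $s>0$. Here $J=[2-\alpha,2+\alpha]\,L/k$ and $J^\circ=[2-\alpha/2,2+\alpha/2]\,L/k$.
\end{itemize}
Let $I_p(x):=x\log\frac xp+(1-x)\log\frac{1-x}{1-p}$. For $\theta\in J$, let $q$ be the symmetric matrix with zero diagonal that maximizes
\[
\cF(q):=\theta\,\tau(q)-\sum_eI_p(q_e),\qquad \tau(q):=\sum_{\{x,y,w\}}q_{xy}q_{yw}q_{xw},
\]
subject to $q_e\in[p,2p]$ on plain pairs, $q_e\in[1-L^{-2},1]$ on core pairs, and $q_{a^*y}=1_{\{y\in N\}}$ on frozen pairs. Put $v_e:=q_e(1-q_e)$ and $\tau_{xy}:=\sum_wq_{xw}q_{yw}$. For a vertex $x$, let $B_x$ be the matrix with entries $\theta q_{yw}\sqrt{v_{xy}v_{xw}}$, where $y,w\ne x$. Define
\begin{align*}
\Lambda_\pi(\theta)&:=\cF(q)-\frac12\sum_x\log\det(I-B_x)+\frac{\theta^2}2\sum_{\{x,y,w\}}v_{xy}v_{yw}v_{xw}+\frac{(\theta np)^3}{36},\\
\sigma_\pi^2(\theta)&:=\sum_ev_e\tau_e^2+\frac{n^3p^3}6.
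\end{align*}
These quantities are finite dimensional. By Lemma \ref{mf}, $q$ is a block matrix whose entries solve at most seven equations, so each $B_x$ is a diagonal matrix plus a matrix of rank at most four. Let $\theta_\pi$ be a minimizer of $\Lambda_\pi(\theta)-\theta t$ over $J$, and call an admissible type \emph{active} if $\theta_\pi\in J^\circ$. Finally, let
\[
m_s:=\binom{n-s}3p^3+s\binom{n-s}2p+\binom s2(n-s)+\binom s3
\]
be the mean of $T$ given that $s$ fixed vertices have degree $n-1$.

\begin{thm}\label{theorem}
Fix $\delta,\gamma>0$. Suppose that $n^{-1+\gamma}\le p\to0$ and $np^2\to\lambda\in[0,\infty]$, and that at least one of the following holds:
\begin{enumerate}
\item[(i)] $p\ge n^{-1/3}$;
\item[(ii)] $\lambda=0$ or $\delta>27/8$;
\item[(iii)] $\min_s|t-m_s|/(n^2p)$ stays bounded away from zero.
\end{enumerate}
Then for every sufficiently small fixed $\alpha>0$,
\begin{equation}\label{main}
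\pp(T\ge t)=(1+o(1))\sum_{\pi\text{ active}}\nu_\pi\,
\frac{\exp(\Lambda_\pi(\theta_\pi)-\theta_\pi t)}{\theta_\pi\,\sigma_\pi(\theta_\pi)\sqrt{2\pi}}.
\end{equation}
Under \textup{(i)} it suffices to sum over the types $(s,0,0)$ and $(0,0,k)$, and under \textup{(ii)} over the types $(0,0,k)$.
\end{thm}

The relevant numbers $m_s$ are spaced about $n^2p/2$ apart. Thus for $n^{-1+\gamma}\le p\ll1$ the only case left open is the one where $p$ is between the orders $n^{-1/2}$ and $n^{-1/3}$, $\delta\le27/8$, and the distance from $t$ to some $m_s$ is a vanishing fraction of this spacing. That case involves moderate deviations of the kind studied in \cite{AOG}, and it is not resolved here. Constant $p$ and $p=n^{-1+o(1)}$ are not treated either.

The exponent $1/3$ is not an artifact of the proof. Below it, the marked vertex really appears.

\begin{cor}\label{cor}
Let $\delta<27/8$ and $p=n^{-a}$ with $1/3<a<1/2$. Write $t=m_s+x^2(m_{s+1}-m_s)$ with $0\le x<1$, and take a subsequence along which $x\to x_0\in(0,1)$. Given $T\ge t$, with probability tending to one, $s$ vertices have degree $(1-o(1))n$ and $n-s-1$ vertices have degree $o(n)$. The remaining vertex has degree $(x_0+o(1))n$ if $x_0<\frac{3a-1}{1-a}$, and degree $(1-o(1))n$ if $x_0>\frac{3a-1}{1-a}$.
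\end{cor}

The proof starts from the structure theorem of \cite{HMS} and then tilts the measure near each pattern, in the manner of Bahadur and Rao \cite{BR}. The nonlinear part of the tilt is handled by a cluster expansion, which has to be cut off, because at very high orders it sees new hub and clique vertices. Several ingredients have earlier sources. Expanding around a planted structure is the strategy of \cite{JPP} for triangle-free graphs. Replacing an exponential by a long Taylor polynomial comes from the method of cumulants \cite{DJS}. Control by the operator norm is used in \cite{CoD,A}, and the form of the corrections in $\Lambda_\pi$ is familiar from Plefka's expansion \cite{P}.

\section{Notation and terminology}
We write $G$ for both the graph and its adjacency matrix. All statements are for large $n$, uniformly over patterns and $\theta$. We take $\alpha\le\gamma/100$, so that $np\ge p^{-100\alpha}$. Two further constants $\eta$ and $\eta_1$ are chosen sufficiently small, in this order. The positive constants $C$ and $c$ may depend on all fixed parameters, and $X\lesssim Y$ means $X\le L^CY$. Set
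\[
r:=p^{\alpha/2},\qquad\rho:=p^{\alpha/5},\qquad\beta:=\theta np/L,\qquad\cV:=\theta^2n^3p^3/12.
\]
Let $M_1$ and $M_2$ be the even integers nearest to $\min(n,n^2p^2)L^{-20}$ and $npL^{-20}$. Since $A\neq\emptyset$ forces $np^2\ge\alpha$, we have
\begin{equation}\label{scales}
np^{1-7\alpha}+1_{\{A\ne\emptyset\}}nL\sqrt r=o(M_1),\qquad np^{1+\alpha/6}=o(M_2).
\end{equation}

In Sections 2--6 a pattern is fixed and the subscript $\pi$ is dropped. We allow slightly more than admissibility: $d$ may be anywhere in $[\eta_1n/2,(1-\eta_1)n]$, and if $k>0$ we only require $|\theta k/L-2|\le2\alpha$. Always $\alpha\le\beta\le3/\alpha$, and $\beta\ge1+\alpha$ if $A\ne\emptyset$.

Pairs that are not frozen are \emph{free}. A core pair is a \emph{clique pair} if it lies in $K$, \emph{heavy} if it lies in $A$, and a \emph{spoke} otherwise. There are $O(n^2p^2)$ core pairs. The \emph{blocks} are $A\setminus\{a^*\}$, $\{a^*\}$, $K$, $N$ and the set of remaining vertices.

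\begin{lmm}\label{mf}
The maximizer $q$ is unique, is constant between any two blocks and within each block, and satisfies $\logit q_e=\logit p+\theta\tau_e$ for all free $e$. Moreover:
\begin{enumerate}
\item[(a)] if $e$ is plain, then $\tau_e\asymp np^2$ and $q_e=p(1+O(pL))$;
\item[(b)] if $e$ is a clique pair, then $\tau_e\sim k$ and $1-q_e\le p^{1-3\alpha}$;
\item[(c)] if $e=ay$ is a spoke with $a\in A$, then $\tau_e\sim np+k1_{\{y\in K\}}$ and $1-q_e=p^{\theta\tau_e/L-1+o(1)}\le r$, and $1-q_e\le p^2$ if $y\in K$;
\item[(d)] if $e$ is heavy, then $1-q_e\le e^{-cL/p}$.
\end{enumerate}
\end{lmm}
\begin{proof}
Consider the map $q_e\mapsto\logit^{-1}(\logit p+\theta\tau_e)$ on the box of allowed matrices. In the four cases we have, respectively, $\tau_e\asymp np^2$; $\tau_e\sim k$; $(1-o(1))(np+k1_{\{y\in K\}})\le\tau_e\le Cnp$; and $cn\le\tau_e\le n$. Hence the image obeys the stated upper bounds and lies in the box.

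Measure a change in $q$ by the maximum of $|\Delta q_e|/p$ over plain pairs and $|\Delta q_e|$ over core pairs. A change of size $\ep$ alters each $\tau_e$ by at most $C\ep\tau_e$. So the map is a contraction, with ratio $O(rL)$. Its unique fixed point has the symmetries of the pattern, and (a) gives the asymptotics in (c). Finally, $\cF$ is strictly concave in each entry, and the map returns the best value of that entry. Thus every maximizer is a fixed point.
\end{proof}

Let $q^0$ equal $p$ on plain pairs, $1$ on core pairs and $q$ on frozen pairs. Then $\|q-q^0\|=o(np)$ in operator norm. A \emph{defect} of $G$ is a plain pair that is an edge, or a core pair that is not. Fix $\kappa\in\{0.05,0.35\}$ and define two events.
\begin{itemize}
\item $\cR_1$: $G$ agrees with $q^0$ on frozen pairs, $\|G-q^0\|\le\eta np$, and each vertex is in at most $\eta n$ defects.
\item $\cR_2$: each vertex of $K$ forms at most $\kappa k$ defects with $K$, and each vertex outside $A\cup K$ forms at most $2\kappa k$.
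\end{itemize}
Put $\cR:=\cR_1\cap\cR_2$. This event does not depend on $\theta$. For $U\subseteq V$, let $\cR_1(U)\supseteq\cR_1$ be the event that the conditions of $\cR_1$ hold for the submatrices indexed by $U$.

Under $\pp_q$ the edges are independent with probabilities $q_e$. Let $\xi:=G-q$. A \emph{monomial} is a set $S$ of two or three free pairs inside one triple of vertices. It is called a \emph{cherry} or a \emph{triangle} accordingly. Put $a_S:=\theta$ for a triangle, and $a_S:=\theta q_g$ for a cherry whose third side is $g$. We say that $g$ \emph{closes} the cherry. Let
\[
T_1:=\sum_e\tau_e\xi_e,\qquad H:=\sum_Sa_S\prod_{e\in S}\xi_e.
\]
Then $T=\tau(q)+T_1+H/\theta$. By the equations in Lemma \ref{mf}, the likelihood ratio cancels the term $\theta T_1$. So for complex $\zeta$,
\begin{equation}\label{tilt}
\ee(e^{(\theta+\zeta)T};\cR)=e^{\cF(q)+\zeta\tau(q)}\,\ee_q(e^{\zeta T_1+(1+\zeta/\theta)H};\cR).
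\end{equation}
Write $H=H_1+H_2+H_3$. Here $H_1$ collects the monomials that avoid $K$, $H_3$ the cherries closed by a clique pair, and $H_2$ the rest. Put $H':=H_1+H_2$, and let $H'_U$ be the part of $H'$ inside $U$. Thus $H_1=H'_{V\setminus K}$.

\section{Concentration inequalities}
We freely use the scalar and matrix Bernstein inequalities, and Talagrand's inequality for convex Lipschitz functions; see \cite{V}. If $y$ is a centered Bernoulli variable with variance $v\le r$, then $\log\ee(e^{uy})$ is at most $vu^2e^{|u|}$ and at most $|u|$. Hence
\begin{equation}\label{mgf}
\log\ee(e^{uy})\le p^{-\alpha/8}vu^2+\frac{8u^2}{\alpha L}1_{\{|u|>\alpha L/8\}}\le\frac{9u^2}{\alpha L}.
\end{equation}

\begin{lmm}\label{cw}
Fix positive $a,b,x_0$ with $bx_0<a$. Let $Y$ be binomial, with at most $h$ trials and success probability at most $p^a$. Put $Z:=bL(Y-\ee Y)^2/h$. Then $\ee(e^Z;Y\le x_0h)\le C$. If $2bx_0<a$, this expectation is at most $1+CL(p^a+\sqrt{p^a/h})$.
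\end{lmm}
\begin{proof}
For $h/L^2\le y\le x_0h$ we have $\pp(Y=y)\le(eL^2p^a)^y$, and $Z\le bx_0Ly$ when $Y=y$. These values contribute $o(1)$. If $Y<h/L^2$, then $Z\le(3b/L)S^2/(hp^a+|S|)$ with $S=Y-\ee Y$. The last ratio has an exponential tail by Bernstein's inequality. For the second claim, use $e^Z\le1+Ze^Z$, the Cauchy-Schwarz inequality, and $\ee(S^4)\le3h^2p^{2a}+hp^a$.
\end{proof}

\begin{lmm}\label{quad}
There is $\eta_0>0$, depending only on $\alpha$, with the following property. Let $y$ be a vector of at most $n$ independent centered Bernoulli variables with variances $v_i\le r$. Let $X$ be a symmetric matrix with zero diagonal, $\|X\|\le\eta_0L$ and $|X_{ij}|\le CL/(np)$. Then
\[
\log\ee(e^{\langle y,Xy\rangle})\le32p^{-\alpha/8}\sum_{i,j}v_iv_jX_{ij}^2+\frac1n.
\]
\end{lmm}
\begin{proof}
By decoupling \cite[Theorem 6.1.1]{V}, the expectation is at most $\ee(e^{\langle y',f\rangle})$, where $f=4Xy$ and $y'$ is an independent copy of $y$. By \eqref{mgf} this is at most $\ee(e^{Z_1+Z_2})$, where
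\[
Z_1:=p^{-\alpha/8}\sum_iv_if_i^2,\qquad Z_2:=\frac8{\alpha L}\sum_if_i^21_{\{|f_i|>\alpha L/8\}}.
\]
We bound $\ee(e^{2Z_1})$ and $\ee(e^{2Z_2})$ separately.

Theorem 5 of \cite{BLM} implies that a nonnegative convex function $Z$ of $y$ with $|\nabla Z|^2\le Z/2$ satisfies $\log\ee(e^Z)\le2\ee(Z)$. This applies to $2Z_1$, a nonnegative quadratic form of norm $o(1)$.

Let $C_\alpha$ denote constants depending only on $\alpha$. For a set $U$ of coordinates, let $g$ be a standard Gaussian vector indexed by $U$. By \eqref{mgf},
\[
\ee(e^{C_\alpha|f_U|^2/L})=\ee(e^{\sqrt{2C_\alpha/L}\,\langle g,f_U\rangle})\le\ee(e^{C_\alpha'\eta_0^2|g|^2})\le2^{|U|}
\]
if $\eta_0$ is small. For $U=\{i:|f_i|>\alpha L/8\}$ we have $4Z_2\le C_\alpha|f_U|^2/L-10L|U|$. Summing over $U$ gives $\ee(e^{4Z_2})\le\exp(2np^{10})$.

Next, $f_i$ has variance at most $CrL^2/\max(1,np^2)$. So by Bernstein's inequality, $\pp(Z_2>0)\le2ne^{-E}$ with $E=c\min(\max(1,np^2)/r,\,np)$. Since $E\gg np^2$ and $E\ge n^c$, the Cauchy-Schwarz inequality gives $\ee(e^{2Z_2})\le1+1/n$.
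\end{proof}

The next bound is of a known kind (compare \cite{BG}). We prove it in the range that we need.

\begin{lmm}\label{norm}
Let $X$ be the matrix $G-\ee(G)$ with the entries of a fixed set of pairs replaced by zero. For each $\ep>0$ we have $\pp(\|X\|\ge\ep np)\le e^{-c(\ep)n^2p^2L}$.
\end{lmm}
\begin{proof}
It suffices to treat the upper triangular part, which we again call $X$. Let $h=\min(n,\lceil\ep_0n^2p^2\rceil)$, with $\ep_0$ small in terms of $\ep$. Split unit vectors as $u=u'+u''$ and $w=w'+w''$, where the first part keeps the $h$ largest coordinates. Then
\[
\langle u,Xw\rangle\le|X^{\mathsf T}u'|+|Xw'|+\langle u'',Xw''\rangle.
\]
For a fixed unit vector $w$, the variables $Z_i=L(Xw)_i^2$ are independent. They have mean at most $pL$, and uniformly exponential tails by \eqref{mgf}. H\"older's inequality gives $\ee(e^{cZ_i})\le1+C(pL)^{1-\gamma/2}$. Hence
\[
\pp(|Xw|\ge\ep np/10)\le\exp(-c\ep^2n^2p^2L+o(n^2p^2)).
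\]
The $h$-sparse unit vectors have a $\frac12$-net of size $\binom nh5^h\le e^{5hL}$, because $\log n\le3L$ when $h<n$. A union bound disposes of the first two terms.

The supremum $Z$ of the third term has $\ee(Z)\le\ee\|X\|=o(np)$. Its summands are bounded by $1/h$ and have total variance at most $p$. Talagrand's inequality for suprema \cite[Theorem 4]{M} gives $\pp(Z\ge2\ee(Z)+u)\le\exp(-c\min(u^2/p,uh))$. For $u=\ep np/10$ the exponent is much larger than $n^2p^2L$, unless $h=n$, in which case $Z=0$.
\end{proof}

Let $P_M(w):=\sum_{j<M}w^j/j!$.

\begin{lmm}\label{trunc}
For every $R_0\ge1$ there is an $R$ with the following property. Let $M\to\infty$ be even, and let a real random variable $X$ and an event $\mathcal A$ satisfy
\[
\ee(X^{2M})\le(2M)!\,R^{-2M}e^M,\quad\ee(e^{1.03X};\mathcal A)\le e^{o(M)},\quad-\log\pp(\mathcal A^c)\gg M.
\]
If $\operatorname{Re}z=1$ and $|z|\le R_0$, then $\|e^{zX}1_{\mathcal A}-P_M(zX)\|_{1.01}\le e^{-M/100}$.
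\end{lmm}
\begin{proof}
Let $Y=(X/M)^M$, so that $\|Y\|_2\le(4/R)^M$. On $\mathcal A\cap\{|X|\le M\}$ the difference is at most $e^M(eR_0)^MY$, by Taylor's theorem. Everywhere,
\begin{equation}\label{poly}
|P_M(zX)|\le e^{R_0M}\max(1,Y).
\end{equation}
So off that event the polynomial is at most $e^{R_0M}(Y+1_{\mathcal A^c})$. Finally, $\ee(e^{1.01X};\mathcal A,|X|>M)\le e^{-0.02M+o(M)}$.
\end{proof}

\section{Exponential moments of $H$}
Here we verify the last two hypotheses of Lemma \ref{trunc} for $H'$ and $H_3$. The matrix Bernstein inequality gives $\ee_q\|\xi\|=o(np)$. Talagrand's inequality and a union bound over sets of defects then give
\begin{equation}\label{typical}
\pp_q(\cR_1^c)\le e^{-cn^2p^2}+e^{-cnL},\qquad\pp_q(\cR_2^c)\le e^{-cnpL}.
\end{equation}
We also use Finner's inequality \cite{F}: if each of a family of independent variables appears in at most two of the functions $F_x\ge0$, then $\ee(\prod F_x)\le\prod\|F_x\|_2$.

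\begin{prop}\label{lap1}
If $\eta$ is small in terms of $\alpha$, then for every $U\subseteq V$,
\[
\ee_q(e^{300|H'_U|};\cR_1(U))\le e^{o(M_1)}.
\]
\end{prop}
\begin{proof}
Restrict all matrices to $U$. On $\cR_1(U)$ we have $\|\xi\|\le2\eta np$. Hence $G$ has $O(n^2p)$ edges and $\sum\xi_e^2=O(n^2p)$. By the Cauchy-Schwarz inequality we may treat triangles and cherries separately, with coefficient $\pm600$.

For triangles, expose the vertices one at a time. The triangles with last vertex $x$ contribute a quadratic form in the row of $x$. Its matrix is $\pm300\theta$ times the part of $\xi$ already exposed, so Lemma \ref{quad} applies. If $x\notin A$, Lemma \ref{mf} bounds the main term in Lemma \ref{quad} by
\[
Cp^{-\alpha/8}\theta^2(p^{2-6\alpha}n^2p+rp^{1-3\alpha}|A|n+r^2|A|^2)\le p^{1-7\alpha}.
\]
If $x\in A$, it is at most $Cp^{-\alpha/8}\theta^2r^2n^2p\le1/p$. The total over all $x$ is $o(M_1)$ by \eqref{scales}.

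For cherries, fix the center $x$, and let $S_W:=\sum_{y\in W}\xi_{xy}$ for each block $W$. Up to sign, $S_W$ is a centered binomial count of defects. For any fixed $\ep\in(0,1)$, the cherries of $H'$ at $x$ contribute, in absolute value, at most
\[
10\,\theta\Bigl(\frac p\ep\sum_{W\not\subseteq A}S_W^2+\frac\ep p\sum_{W\subseteq A}S_W^2\Bigr)+\theta\Bigl(p\sum_y\xi_{xy}^2+|A|\Bigr).
\]
The last term sums to $O(npL)$. To the rest we apply Finner's inequality over $x$, and then Lemma \ref{cw} to each block. For $W\subseteq A$, take $h=np^2/\alpha$ and $x_0=1$, and choose $\ep$ small in terms of $\alpha$. For $W\not\subseteq A$, take $h=n$ and $x_0=\eta$, and choose $\eta$ small in terms of $\ep$ and $\alpha$. The resulting factor is $1+O(Lp^{1-3\alpha})$ if $x\notin A$ and $W\not\subseteq A$. Otherwise it is $1+O(L\sqrt r)$. Now use \eqref{scales}.
\end{proof}

\begin{prop}\label{lap2}
We have $\ee_q(e^{1.03H_3};\cR_2)\le e^{o(M_2)}$.
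\end{prop}
\begin{proof}
Let $X_x$ be the part of $H_3$ centered at $x$, and let $Y$ count the defects between $x$ and $K$. Then $X_x\le\theta(Y-\ee Y)^2/2$. The variables $X_x$ with $x\notin K$ are independent of each other and of those with $x\in K$. By Finner's inequality it suffices to bound $\ee_q(e^X;\mathcal B)$, where $X=1.03X_x$ if $x\notin K$, $X=2.06X_x$ if $x\in K$, and $\mathcal B$ is the restriction that $\cR_2$ puts on $Y$.

Lemma \ref{cw} with $h=k$ gives $\ee_q(e^{1.01X};\mathcal B)\le C$. Indeed, we may take $(b,x_0,a)$ to be $(2.2,0.35,1-3\alpha)$ for $x\in K$, $(1.1,1,2)$ for $x\in A$, and $(1.1,0.7,1-3\alpha)$ otherwise. Since $e^X\le1+X+X^2$ when $X\le1$, H\"older's inequality gives
\[
\ee_q(e^X;\mathcal B)\le1+\ee_q(X^2)+C\,\pp_q(X>1)^{1/101}.
\]
Here $\ee_q(X^2)\le C\theta^2k^2p^{2-6\alpha}$, and Bernstein's inequality gives $\pp_q(X>1)\le\exp(-p^{-c})$. The product over $x$ is at most $\exp(np^{2-7\alpha})$.
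\end{proof}

\section{Cluster expansion}
Fix $R\ge1$. In this section $|z_1|,|z_2|,|z_3|\le R$, and either $|\zeta|\le1/(np)$, or $\zeta$ is imaginary with $|\zeta|\le R\theta$. Let $\ee_\zeta(X):=\ee_q(Xe^{\zeta T_1})/\ee_q(e^{\zeta T_1})$. This is a complex product measure. For heavy $e$ put $\bar v_e:=e^{-cL/p}$ and $\omega_e:=|\zeta|n$. For the other free pairs put $\bar v_e:=v_e$ and $\omega_e:=|e^{\zeta\tau_e}-1|$. By Lemma \ref{mf},
\begin{equation}\label{single}
|\ee_\zeta(\xi_e^j)|\le C_0\bar v_e\quad(j\ge1),\qquad|\ee_\zeta(\xi_e)|\le C_0\bar v_e\omega_e,
\end{equation}
and $\omega_e=O(pL)$ for plain $e$. Let $D:=\sum v_e\omega_e^2$, the sum being over pairs that are not heavy. Then $c|\zeta|^2n^4p^5\le D\le C|\zeta|^2\sigma^2$.

A \emph{polymer} is a nonempty multiset $P$ of monomials that is connected through shared pairs, with at most $200M_1$ members from $H'$ and at most $200M_2$ from $H_3$. Let $\mu_S$ be the multiplicity of $S$, let $F=F(P)$ be the set of pairs used, and let $n_e$ be the number of members containing $e$. A \emph{leaf} is a pair with $n_e=1$. Define
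\[
w(P):=\prod_S\frac{(z_Sa_S)^{\mu_S}}{\mu_S!}\prod_{e\in F}\ee_\zeta(\xi_e^{n_e}),
\]
where $z_S=z_i$ if $S$ belongs to $H_i$. Let $\Xi(\zeta;z_1,z_2,z_3)$ be the sum of $\prod w(P)$ over all families of polymers with disjoint sets of pairs. Expanding the exponential shows the following.
\begin{quote}
$(*)$ The Taylor coefficients of $\Xi$ and of $\ee_\zeta(e^{z_1H_1+z_2H_2+z_3H_3})$ agree up to total degree $200M_1$ in $(z_1,z_2)$ and degree $200M_2$ in $z_3$.
\end{quote}

\begin{prop}\label{cluster}
The function $\Xi$ has an analytic logarithm, and
\begin{equation}\label{crude}
\log\Xi=z_1^2\,\cV+O(np^{1+\alpha/6}+D/L).
\end{equation}
Moreover, $\cF(q)+\log\Xi(0;1,1,1)=\Lambda(\theta)+o(1)$.
\end{prop}

We first set up weights for counting polymers. Let $\ep_e:=L^{-2}$ for plain pairs and $\ep_e:=1$ for core pairs. Put $\hat a_S:=Ra_S/\prod_{e\in S}\ep_e$. By \eqref{single}, $|\ee_\zeta(\xi_e^j)|\le C_0\bar v_e\ep_e^{2-j}$ for all $j\ge1$. Hence
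\[
|w(P)|\le\bar w(P):=\prod_S\frac{\hat a_S^{\mu_S}}{\mu_S!}\prod_{e\in F}C_0\ep_e^2\bar v_e.
\]
Let $u_e:=2C_0e^{11}pL^{-4}$ for plain pairs, $u_e:=p^2$ for heavy pairs, and $u_e:=p^{\alpha/4}$ for the other core pairs. Put
\[
b_e:=\sum_{S\ni e}\hat a_S\prod_{f\in S\setminus e}u_f.
\]
We estimate $b_e$ by summing over the third vertex of $S$.
\begin{itemize}
\item If $e$ is plain, a vertex of $A$ contributes $O(L^6\theta)$, a vertex of $K$ contributes $O(L^6\theta p)$, and any other vertex $O(L^6\theta p^2)$. So $b_e=O(L^7p)$.
\item If $e$ is a spoke or a clique pair, the three contributions are $O(L^6\theta)$, $O(\theta p^{\alpha/4})$ and $O(\theta pL^{-2})$. So $b_e=O(1/L)$.
\item If $e$ is heavy, then $b_e=O(n\theta p^{\alpha/4})=o(L/p)$.
\end{itemize}
Let $b_e^*:=b_e$ for heavy pairs and $b_e^*:=1$ otherwise, and put $\tilde u_e:=C_0\ep_e^2\bar v_e\exp(10+b_e^*)$. Then
\begin{equation}\label{ub}
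\tilde u_e\le u_e,\qquad\tilde u_e\le\rho u_e\text{ for core }e,\qquad u_eb_e\le\rho,\qquad\sum_eu_eb_e\lesssim n^2p^2.
\end{equation}

Order the members of a polymer so that each one after the first shares a pair with an earlier one. Each of them brings at most one new vertex. The number that bring none is the \emph{excess} of the polymer, and it does not depend on the order.

\begin{lmm}\label{count}
For every free pair $e$,
\[
\sum_{P:\,e\in F(P)}\bar w(P)e^{|F|}\le\tilde u_eb_e.
\]
For $i=1,2$, the polymers of excess at least $i$ contribute $\lesssim u_eb_e(np)^{-i}$ to this sum. The latter bound gains a factor $\rho$ if we keep only polymers that have a core pair or at least four vertices.
\end{lmm}
\begin{proof}
Fix $j=|F|$, so that $j\le CM_1$. Fix also a member $S_0\ni e$, and declare its pairs discovered. Repeatedly examine the first unexamined monomial, in some fixed order, that has both a discovered and an undiscovered pair. If it belongs to $P$, accept it and declare its pairs discovered. When this \emph{run} ends, all of $F$ is discovered. The polymer is determined by $S_0$, the run, and a multiset of \emph{remaining} monomials inside $F$.

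Let $\Theta:=\max(1,np/(L^8j^3))$. Give a bonus factor $\Theta$ to each accepted monomial that brings no new vertex, and to each remaining monomial. Give a bonus factor $p^{-1/2}$ to each accepted monomial that brings a new vertex and whose discovered pair is plain. There are at most $j^3$ monomials on the vertices of $F$. So if $\Theta>1$, their total $\sum\Theta\hat a_S$ is at most $1$.

\emph{The remaining monomials.} Given $F$, we claim that their total weight, with bonuses, is at most $e^{3j}$. This is clear if $\Theta>1$. Otherwise, note that $F$ contains at most $j^{3/2}$ triangles and at most $j^2$ cherries. At most $2|A|j$ of the cherries are closed by a pair meeting $A$, and at most $2kj$ by a clique pair. So the monomials of $H'$ inside $F$ satisfy
\[
\sum\hat a_S\le RL^6\theta(j^{3/2}+2pj^2+2|A|j)\le j,
\]
and they contribute a factor at most $e^j$. For those of $H_3$ the sum is at most $RL^4\theta\min(j^2,2kj)$, which is at most $j$ if $j\le npL^{-10}$. For larger $j$ it is at most $L^6j$. But at most $200M_2$ of these monomials are used, so they contribute at most $(L^6)^{200M_2}e^j\le e^{2j}$. This proves the claim.

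\emph{The runs.} Consider a random run in which an examined monomial $S$ is accepted with odds $o_S$, where $o_S$ is $\hat a_S$, times its bonus, times the product of $u_f$ over its undiscovered pairs. The probabilities of the runs sum to one, so
\[
\sum_{\text{runs}}\ \prod_{S\text{ accepted}}o_S\cdot\exp\Bigl(-\sum_{S\text{ examined}}o_S\Bigr)\le1.
\]
Take a run with $|F|=j$. The examined monomials with a bonus $\Theta>1$ have total odds at most $1$. The others with one discovered pair have total odds at most $\sum_{f\in F}b_f^*$. The others with two discovered pairs have total odds at most
\[
CL^6\theta(pj^2+|A|j+kjp^{\alpha/4})\le j.
\]

Combining the two estimates, the sum of $\bar w(P)$ times its bonuses, over $P$ with $e\in F$ and $|F|=j$, is at most $e^{-5j}\tilde u_eb_e$. By \eqref{ub}, a factor $\rho$ is left to spare for each core pair, if $\tilde u_e$ is replaced by $u_e$. A polymer of excess at least $i$ has bonus at least $(np/(L^8j^3))^i$. If it has four vertices and no core pair, it has the further bonus $p^{-1/2}$. Summing over $j$ proves the lemma.
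\end{proof}

\begin{proof}[Proof of Proposition \ref{cluster}]
Call a polymer a \emph{stack} if it consists of copies of one triangle whose three pairs are plain. For $i=1,2$, the sum of $\bar w(P)e^{|F|}$ over polymers of excess at least $i$ is
\begin{equation}\label{excess}
\lesssim(np)^{2-i},\quad\text{and}\quad\lesssim\rho(np)^{2-i}\text{ if stacks are left out.}
\end{equation}
This follows from Lemma \ref{count} and \eqref{ub}, except for polymers on three vertices that use only plain pairs and contain a cherry. Those with $\ell\ge i+1$ members have total weight at most $n^3p^4(L^C\theta)^\ell$. Indeed, either the polymer carries the factor $p^4$, or it lies on one of the $O(n^3p^2)$ triples with a clique pair and carries $p^2$. So \eqref{excess} holds for them too.

In a polymer of excess zero, adding the next member never lowers the number of leaves, so there are at least two. By \eqref{single}, each leaf $f$ improves the bound $|w|\le\bar w$ by the factor $\omega_f/\ep_f$. Bound the product of two such factors by the larger square, and apply Lemma \ref{count} at that leaf. This bounds the sum of $|w(P)|e^{|F|}$ over these polymers by
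\begin{equation}\label{trees}
\sum_e(\omega_e/\ep_e)^2\tilde u_eb_e=O(D/L).
\end{equation}
Here the heavy pairs contribute at most $|A|^2|\zeta|^2n^2e^{-cL/p}=o(D/L)$.

Let $\chi:=\max_e\sum_{P:\,e\in F(P)}|w(P)|e^{|F|}\le\rho$. For every $P$, the sum of $|w(P')|e^{\chi|F(P')|}$ over polymers $P'$ sharing a pair with $P$ is at most $\chi|F(P)|$. By the theorem of Koteck\'y and Preiss \cite{KP}, this implies that $\log\Xi$ is analytic, and that deleting all these $P'$ changes it by at most $\chi|F(P)|$. Multiply all weights by a parameter in $[0,1]$ and differentiate in it. This gives
\begin{equation}\label{kp}
\Bigl|\log\Xi-\sum_Pw(P)\Bigr|\le\chi\sum_P|w(P)|e^{|F|}.
\end{equation}
For plain $e$ we have $\ee_\zeta(\xi_e^2)=p(1+O(pL))$, and all but a fraction $O(p)$ of the triples avoid $A\cup K$. So the stacks with two members sum to $z_1^2\cV+O(np^2L^3)$. Now \eqref{crude} follows from \eqref{excess}--\eqref{kp}.

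Next let $\zeta=0$ and $z_1=z_2=z_3=1$. Polymers with a leaf now have weight zero. So Lemma \ref{count} gives $\chi\lesssim\rho/(np)$, and the right side of \eqref{kp} is $o(1)$. By \eqref{excess}, the polymers of excess at least two contribute $o(1)$ apart from stacks. The stacks with three members give $(\theta np)^3/36+o(1)$, and the larger ones give $o(1)$.

It remains to list the polymers of excess one without leaves. The last member $S$ cannot bring a new pair. So the earlier members form a polymer $P'$ of excess zero whose leaves all lie in $S$.

Suppose that $S$ is a triangle. Each pair of $P'$ appears together with the later of its two endpoints. So the member that brought the last vertex of $S$ equals $S$. If $P'$ had another member, then reordering it from $S$ would show a leaf outside $S$. Thus $P$ is a doubled triangle. These polymers give the third term of $\Lambda$.

Suppose that $S$ is a cherry. Then $P'$ has only two leaves, so it is a path of cherries through pairs $e_1,\dots,e_\ell$, and $S=\{e_1,e_\ell\}$. Each $e_{i+1}$ consists of an endpoint of $e_i$ and a new vertex. As $e_\ell$ meets $e_1$, all the $e_i$ share a vertex $x$. For given $x$ and $\ell$, these polymers sum to the part of $\operatorname{tr}(B_x^\ell)/(2\ell)$ that comes from closed walks with distinct vertices.

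By Lemma \ref{mf},
\[
\operatorname{tr}(B_x^2)\le\theta^2r^2(4p^2n^2+k^2+2|A|n)=o(1),
\]
so the terms with $\ell>M_2$ are negligible. The walks with a repeated vertex have $\ell\ge4$, and they contribute at most $\ell^2\|B_x\|^{\ell-4}\sum_y(B_x^2)_{yy}^2$. Apply Lemma \ref{count} and \eqref{excess} to doubled cherries. This gives $(B_x^2)_{yy}\lesssim1/(np)$ and $\sum_x\operatorname{tr}(B_x^2)\lesssim\rho np$, so these walks contribute $o(1)$ in total. What is left is
\[
\sum_x\sum_{\ell\ge2}\frac{\operatorname{tr}(B_x^\ell)}{2\ell}=-\frac12\sum_x\log\det(I-B_x).\qedhere
\]
\end{proof}

\section{Tail asymptotics for a single pattern}
Let $\Lambda^*(\theta):=\log\ee(e^{\theta T};\cR)$, and let $m(\theta)$ be its derivative.

\begin{prop}\label{local}
For both values of $\kappa$, the following hold.
\begin{enumerate}
\item[(a)] $\Lambda^*(\theta)=\Lambda(\theta)+o(1)=\cF(q)+\cV+o(np)$.
\item[(b)] $m'(\theta)\sim\sigma^2$ and $m(\theta)=\tau(q)+O(n^2p^2L+\sigma^2/(npL))$.
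\item[(c)] If $\theta=\theta_\pi\in J^\circ$, then $\pp(\{T\ge t\}\cap\cR)\sim e^{\Lambda(\theta)-\theta t}/(\theta\sigma\sqrt{2\pi})$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $R_0\ge1$. Let $\zeta$ be imaginary, and suppose that $z:=1+\zeta/\theta$ satisfies $|z|\le R_0$. We first show that
\begin{equation}\label{key}
\ee_q(e^{\zeta T_1+zH};\cR)=\ee_q(e^{\zeta T_1})\,\Xi(\zeta;z,z,z)+O(e^{\cV-cM_2}).
\end{equation}

By $(*)$, \eqref{crude} and Cauchy's estimates, for any fixed $R$,
\[
|\ee_q(X^j)|\le j!\,R^{-j}e^{o(M)}\qquad(j\le200M).
\]
This holds with $M=M_2$ for $X=H_3$, and with $M=M_1$ for $X=H'$, $X=H_1$ and $X=H_1+101H_2$. Together with Section 4, it shows that Lemma \ref{trunc} applies to these four variables, with the events $\cR_2$, $\cR_1$, $\cR_1(V\setminus K)$ and $\cR_1$ respectively. For the last two variables take $z=1$. Then the lemma, $(*)$, Cauchy's estimates and \eqref{crude} give
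\begin{equation}\label{two}
\ee_q(e^{H_1};\cR_1(V\setminus K))\le e^{\cV+o(M_2)},\qquad\ee_q(e^{H_1+101H_2};\cR_1)\le e^{\cV+o(M_2)}.
\end{equation}

Put $Q_1=P_{M_1}(zH')$ and $Q_2=P_{M_2}(zH_3)$. Let $\Delta_1=e^{zH'}1_{\cR_1}-Q_1$ and $\Delta_2=e^{zH_3}1_{\cR_2}-Q_2$. Then
\[
e^{zH}1_{\cR}-Q_1Q_2=\Delta_1Q_2+e^{zH'}1_{\cR_1}\Delta_2.
\]
By \eqref{poly}, $\|Q_2\|_{101}\le e^{CM_2}$, so $\ee_q|\Delta_1Q_2|\le e^{-cM_1}$. The variable $\Delta_2$ depends only on pairs meeting $K$, so it is independent of $H_1$ and of $\cR_1(V\setminus K)$. By H\"older's inequality, the expected modulus of the second term is at most
\[
\ee_q(e^{H_1+101H_2};\cR_1)^{\frac1{101}}\,\ee_q(e^{H_1};\cR_1(V\setminus K))^{\frac{100}{101}}\,\|\Delta_2\|_{1.01}.
\]
By \eqref{two} this is at most $e^{\cV-cM_2}$.

By $(*)$, $\ee_q(e^{\zeta T_1}Q_1Q_2)$ is a Taylor polynomial of the function $\ee_q(e^{\zeta T_1})\Xi(\zeta;z',z',z_3)$, evaluated at $z'=z_3=z$. We have $|\ee_q(e^{\zeta T_1})|\le e^{-D/2}$. So by \eqref{crude}, the function has modulus at most $\exp(\operatorname{Re}(z'^2)\cV+o(M_2))$ for $|z'|,|z_3|\le R$. Apply Cauchy's estimates first in $z_3$, at $z'=z$, where $\operatorname{Re}(z^2)\le1$, and then in $z'$, using $\cV=o(M_1)$. The omitted terms are $O(e^{\cV-M_2})$, which proves \eqref{key}.

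Taking $\zeta=0$ and using \eqref{tilt} and Proposition \ref{cluster} gives (a). Now let $\ee^*$ denote expectation under the law proportional to $e^{\theta T}1_{\cR}\pp$, and put
\[
\Psi(\zeta):=\zeta\tau(q)+\log\ee_q(e^{\zeta T_1})+\log\Xi(\zeta;z,z,z),\qquad z=1+\zeta/\theta.
\]
By \eqref{tilt} and \eqref{key}, for imaginary $\zeta=O(\theta)$,
\begin{equation}\label{char}
\ee^*(e^{\zeta T})=e^{\Psi(\zeta)-\Psi(0)}+O(e^{-cM_2}).
\end{equation}
The function $\Psi$ is analytic for $|\zeta|\le1/(np)$. There \eqref{crude} gives
\[
\log\Xi=z^2\cV+O(np^{1+\alpha/6}+|\zeta|^2\sigma^2/L).
\]
Cauchy's estimates show that $\Psi'(0)=\tau(q)+O(n^2p^2L+\sigma^2/(npL))$, and that for $|\zeta|\le1/(2np)$,
\begin{equation}\label{second}
\Psi''(\zeta)=\sigma^2(1+O(|\zeta|np)+o(1)).
\end{equation}
In particular $\Psi'''(0)=O(\sigma^2np)$. The error in \eqref{char} is smaller than every power of $n$, and $T\le n^3$. By finite differences, the first three cumulants of $T$ under $\ee^*$ therefore equal the derivatives of $\Psi$ at $0$, up to $o(1)$. This proves (b), and also $m''(\theta)=O(\sigma^2np)$.

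For (c), note that $np=o(\sigma)$ and $\theta\sigma\to\infty$. So $m'$ is nearly constant within distance $1/\sigma$ of $\theta=\theta_\pi$. By (a), $\theta$ minimizes $\Lambda^*(\theta)-\theta t$ up to $o(1)$. Hence $m(\theta)=t+o(\sigma)$.

For imaginary $\zeta$ with $|\zeta|\le c/(np)$, \eqref{second} gives $\operatorname{Re}\Psi(\zeta)-\Psi(0)\le-|\zeta|^2\sigma^2/4$. For $c/(np)\le|\zeta|=O(\theta)$, \eqref{crude} gives
\[
\operatorname{Re}\Psi(\zeta)-\Psi(0)\le-D/3-|\zeta|^2n^3p^3/12+o(np)\le-cnp.
\]
Let $\phi$ be integrable, with compactly supported Fourier transform. Fourier inversion, \eqref{char} and \eqref{second} yield
\[
\ee^*\phi(\theta(T-t))=\frac{\int\phi+o(1)}{\theta\sigma\sqrt{2\pi}}.
\]
The function $e^{-u}1_{\{u\ge0\}}$ lies between two such functions whose integrals are arbitrarily close to $1$ \cite{GV}. Since
\[
\pp(\{T\ge t\}\cap\cR)=e^{\Lambda^*(\theta)-\theta t}\,\ee^*(e^{-\theta(T-t)};T\ge t),
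\]
part (c) follows.
\end{proof}

\section{Tail bound for graphs that follow no pattern}
We now show that the events $\cR$ cover almost all of the upper tail. Let $\varphi(u):=\lfloor u\rfloor+(u-\lfloor u\rfloor)^{1/2}$. Let $\mathcal X$ be $\{0\}$ if $\lambda=0$, $\{0,1\}$ if $\lambda=\infty$, and $\{0,3\lfloor\delta\lambda/3\rfloor/(\delta\lambda),1\}$ otherwise. For $x\in\mathcal X$ put
\[
k_x:=(\delta(1-x))^{1/3}np,\qquad\psi(x):=\frac{(\delta(1-x))^{2/3}}2+\lim_{n\to\infty}\frac{\varphi(x\delta np^2/3)}{np^2}.
\]
Let $\psi_*$ be the minimum of $\psi$ over $\mathcal X$. In this section, `with high probability' refers to the law of $G$ given $T\ge t$.

\begin{thm}[{\cite[Theorems 1.7 and 1.8]{HMS}}]\label{hms}
We have $-\log\pp(T\ge t)\sim\psi_*n^2p^2L$. For each $\ep>0$, with high probability there are $x\in\mathcal X$ and sets $U,W\subseteq V$ with the following properties. First, $|U|\ge(1-\ep)k_x$, and $G[U]$ has minimum degree at least $(1-\ep)|U|$. Second, at least $\lfloor(1-\ep)|W|\rfloor$ vertices of $W$ have degree at least $(1-\ep)n$, and at least $(1-\ep)n\varphi(x\delta np^2/3)$ edges leave $W$.
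\end{thm}

We take $U=\emptyset$ if $x=1$, and $W=\emptyset$ if $x=0$. Define a family $\cT$ of types as follows.
\begin{itemize}
\item For each minimizer $x<1$ of $\psi$, include the types $(s_x,0,k)$ with $|k/k_x-1|\le0.01$. Here $s_0=0$, and $s_x=x\delta\lambda/3$ for $x>0$.
\item If $1$ is a minimizer, include all types $(s,d,0)$ with $|A|\le np^2/\alpha$ and with $d=0$ or $\eta_1n/2\le d\le(1-\eta_1)n$.
\end{itemize}
Since $\psi(x)\ge(\delta(1-x))^{2/3}/2+x\delta/3$, concavity shows that $0$ is the only minimizer when $\delta>27/8$. In particular, the types of the first kind are admissible for small $\alpha$.

\begin{prop}\label{cover}
Let $\kappa=0.35$. With high probability, $\cR$ holds for some pattern whose type is in $\cT$.
\end{prop}
\begin{proof}
Choose constants $\ep\ll\ep_1\ll\eta_1$, and take $x,U,W$ from Theorem \ref{hms}. In this proof $C$ depends only on $\delta$ and $\lambda$. By a union bound we may assume that $|U|\le Cnp$ and $|W|\le Cnp^2$.

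Let $E_0$ be the set of pairs that meet $W$ or lie inside $U$. It contains at least $(\psi(x)-C\ep)n^2p^2$ edges. There are $e^{O(n^2p^2)}$ choices for $U$, $W$ and $G\cap E_0$, and the other pairs are independent of those in $E_0$. Take a union bound, apply Lemma \ref{norm}, and compare with $\pp(T\ge t)$. With high probability, $E_0$ contains at most $(\psi_*+\ep)n^2p^2$ edges, and
\begin{equation}\label{rest}
\bigl\|\bigl((G_e-p)1_{\{e\notin E_0\}}\bigr)_e\bigr\|\le\ep_1np.
\end{equation}
In particular, $x$ is a minimizer. Since $n^2p\gg n+n^2p^2L$, Chernoff's bound also lets us assume that
\begin{equation}\label{sets}
\text{every }S\subseteq V\text{ spans }p|S|^2/2+o(n^2p)\text{ edges.}
\end{equation}

We use the following switching principle twice. Suppose that a subset of $\{T\ge t\}$ can be mapped into $\{T\ge t\}$ so that each graph loses at least $cn$ edges and each image has $e^{O(n)}$ preimages. Then the subset has conditional probability at most $e^{O(n)}(2p)^{cn}=o(1)$.

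\emph{The case $x=1$.} Suppose that two vertices have degrees $x_1n\ge x_2n$, both in $[\eta_1n,(1-\eta_1)n]$. Rewire them to have degrees about $(x_1+\eta_1/2)n$ and $(x_2-\eta_1/2-\eta_1^2/10)n$. By \eqref{sets}, this increases $T$. So with high probability at most one vertex has its degree in that interval.

Let $A$ be the set of vertices of degree at least $\eta_1n$. Mark the exceptional vertex, if there is one, and let $N$ be its neighborhood outside $A$. By \eqref{rest}, $|A\setminus W|\le C\ep_1^2np^2/\eta_1^2$. Every vertex is in at most $2\eta_1n$ defects. So the rows and columns of $G-q^0$ indexed by $A\cup W$ have Frobenius norm at most $C\sqrt{\eta_1}np$. Together with \eqref{rest}, this gives $\cR$.

\emph{The case $x<1$.} Here $|W|\le C$. The two bounds on the number of edges in $E_0$ show that $|U|=(1+O(\ep))k_x$. They also show that $s_x$ vertices of $W$ have degree at least $(1-C\ep)n$, and that any other vertex of $W$ has degree at most $C\ep n$. Let $A$ consist of these $s_x$ vertices. Let $K$ be the set of vertices outside $A$ with at least $2|U|/3$ neighbors in $U$.

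Then $K\supseteq U\setminus A$, and $|K\setminus U|\le C\ep_1^2np$ by \eqref{rest}. Hence $\cR_2$ holds and $\|G-q^0\|\le C\ep_1np$. If $\lambda<\infty$, the norm bound shows that each vertex is in at most $C\ep_1^2n^2p^2\le\eta n$ defects.

If $\lambda=\infty$, then $\delta\ge27/8$, so $k\ge1.45np$. Suppose that a vertex $w$ has degree $x_1n\ge\eta n/2$. Delete all its edges. By \eqref{sets}, this destroys $(x_1^2/2+o(1))n^2p$ triangles. By the norm bound, all but $O(np)$ vertices have at most $\ep_1k$ neighbors in $K$. Choose $\lceil1.2x_1n^2p/k^2\rceil$ of them, other than $w$, and join them to all of $K\setminus\{w\}$. This creates at least $0.58x_1n^2p$ triangles and adds at most $0.85x_1n$ edges. The original graph is determined by $w$, its neighborhood, $K$, the chosen vertices and the added edges, for which there are $e^{O(n)}$ possibilities. So with high probability no such $w$ exists, and $\cR$ holds.
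\end{proof}

\section{Proof of Theorem \ref{theorem}}
\subsection*{Lower bound}
Take $\kappa=0.05$. We claim that the events $\cR$ of distinct admissible patterns are disjoint. On $\cR$, the degrees determine $A$, $a^*$ and $N$, since $\eta\ll\alpha$. If two cliques $K$ and $K'$ both fit $G$, then $\|1_K1_K^{\mathsf T}-1_{K'}1_{K'}^{\mathsf T}\|\le3\eta np$. Applying this matrix to $1_K$ and to $1_{K'}$ gives $|K\triangle K'|\le0.01|K|$, and then $\cR_2$ forces $K=K'$. By Proposition \ref{local}(c), $\pp(T\ge t)$ is therefore at least the right side of \eqref{main}.

\subsection*{Upper bound}
Take $\kappa=0.35$. Put
\[
\Phi_\pi(\theta):=\log\nu_\pi+\Lambda_\pi(\theta)-\theta t,\qquad f(\pi):=\Phi_\pi(\theta_\pi).
\]
By Markov's inequality and Proposition \ref{local}(a), the patterns of type $\pi$ contribute at most $2e^{f(\pi)}$ to the tail. An active type contributes its term in \eqref{main}, up to a factor $1+o(1)$, and this term is at least $n^{-5}e^{f(\pi)}$.

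Say that $\pi\in\cT$ is \emph{beaten} if $f(\pi')\ge f(\pi)+np$ for some $\pi'\in\cT$. We will show that every type in $\cT$ that is not active is beaten. Then the maximum of $f$ is attained at an active type, and the at most $n^3$ beaten types are negligible. The upper bound then follows from Proposition \ref{cover}.

We need three facts. Write $x=d/n$ and $g_\beta(x):=\beta x^2/2-x$. The first fact is
\begin{align}
\Phi_{(s,0,k+1)}-\Phi_{(s,0,k)}&=(\theta k/(2L)-1+o(1))\,kL,\label{mv1}\\
\Phi_{(s,d+\lceil np\rceil,0)}-\Phi_{(s,d,0)}&=(\beta x-1+o(1))\,npL,\label{mv2}\\
\Phi_{(s,d,0)}-\Phi_{(s,0,0)}&=(g_\beta(x)+o(1))\,nL,\label{mv3}\\
\Phi_{(s+1,0,0)}-\Phi_{(s,0,0)}&=(g_\beta(1)+o(1))\,nL.\label{mv4}
\end{align}
By Proposition \ref{local}(a), it suffices to compare the maxima of $\cF$; the changes in $\log\nu_\pi$ are absorbed by the error terms. Take the maximizer for either type, and reset the pairs whose status changes to their values in $q^0$ for the other type. This gives an allowed matrix for the other type. Going from the smaller type to the larger, $\sum I_p(q_e)$ grows by asymptotically $kL$, $npL$, $dL$ and $nL$ in the four cases. By Lemma \ref{mf}, $\tau(q)$ grows by asymptotically $k^2/2$, $dnp^2$, $d^2p/2$ and $n^2p/2$. The same holds in reverse, and this proves \eqref{mv1}--\eqref{mv4}.

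The second fact comes from Proposition \ref{local}. Up to $o(1)$, $\Phi_\pi$ equals a convex function with derivative $m(\theta)-t$ and second derivative at least $n^4p^5/3+n^3p^3/7$. The minimizer of that function over $J$ is $(1+o(1))\theta_\pi$. If $\theta\in J$ and $|\theta/\theta_\pi-1|\ge c$, it follows that
\begin{equation}\label{convex}
\Phi_\pi(\theta)\ge f(\pi)+c'L^2(np+n^2p^3).
\end{equation}
By convexity, this persists beyond an endpoint of $J$ that is far from $\theta_\pi$.

The third fact follows from Proposition \ref{local}(b) and Lemma \ref{mf}. We have
\begin{equation}\label{mean1}
m(\theta)\sim n^3p^3/6+k^3/6+(s+x^2)n^2p/2.
\end{equation}
For the type $(s,0,0)$, comparing $\tau(q)$ with $\tau(q^0)=m_s$ gives
\begin{equation}\label{mean2}
|m(\theta)-m_s|\le C_0\theta n^2p(np^2+s)^2+sn^2p^{\beta+o(1)}+o(n^2p),
\end{equation}
where $C_0$ is absolute. The first term accounts for the plain pairs and the second for the spokes.

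\emph{Types with $k>0$.} Suppose that $\theta_\pi k/L>2+\alpha/2$. Then $m(\theta)\le t$ somewhere in $J$. By \eqref{mean1}, $k$ is at most $1+o(1)$ times the middle of its range, so $(s,0,k+1)\in\cT$. Consider $\theta$ in the interval of this new type. If $\theta k/L\ge2+\alpha/4$, then $\theta$ lies in the old interval, and \eqref{mv1} is a gain of order $npL$. Otherwise \eqref{convex} gives a margin of order $npL^2$, which exceeds any loss in \eqref{mv1}. So $\pi$ is beaten. If $\theta_\pi k/L<2-\alpha/2$, the same argument applies with $k-1$.

Under (ii) there are no other types in $\cT$, and $s=0$. From now on assume (i) or (iii), and write $\beta_\pi=\theta_\pi np/L$.

\emph{Types with $d>0$.} If $x<1.7\alpha$, then $g_\beta(x)\le-0.15x$ throughout $J$, so $(s,0,0)$ beats $\pi$. If $x>1-1.7\alpha$, then throughout $J$,
\[
g_\beta(1)-g_\beta(x)=(1-x)(\beta(1+x)/2-1)\ge c,
\]
so $(s+1,0,0)$ beats $\pi$. Now let $x$ lie between these bounds. If $\beta_\pi>1/(1.5\alpha)$, increase $d$ by $\lceil np\rceil$. By \eqref{mv2}, this gains at least $cnpL$ when $\beta\ge1/(1.6\alpha)$, and \eqref{convex} covers the smaller $\beta$. If $\beta_\pi<1+1.5\alpha$, decrease $d$ instead, using $\beta x\le1-0.1\alpha$ for $\beta\le1+1.6\alpha$.

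Under (i), every type with $d>0$ is beaten. Indeed, by strict convexity of $g_\beta$, passing to one of $(s,0,0)$ and $(s+1,0,0)$ gains $cnL$ near $\theta_\pi$. Elsewhere the margin in \eqref{convex} is much larger than $nL$. Since $\lambda=\infty$ under (i), this gives the last assertion of the theorem.

\emph{Types $(s,0,0)$ with $\beta_\pi>1/(1.5\alpha)$.} Here $m(\theta)\le t$ for $\beta\le1/(1.52\alpha)$, so $s\le\delta np^2$ by \eqref{mean1}. Pass to $(s,\lceil4\alpha n\rceil,0)$. By \eqref{mv3}, this gains at least $(\alpha+o(1))nL$ when $\beta\ge1/(1.6\alpha)$, and it never loses more than $(4\alpha+o(1))nL$.

Let $\theta_2$ correspond to $\beta=1/(1.55\alpha)$. If $t-m(\theta_2)\ge300\alpha^2n^2p$, then $\Phi_\pi(\theta)\ge f(\pi)+5\alpha nL$ for $\beta\le1/(1.6\alpha)$, and $\pi$ is beaten. Otherwise $m$ increases by at most $300\alpha^2n^2p$ between $\beta=1/(1.55\alpha)$ and $\beta=1/(1.52\alpha)$. As $m'\ge n^4p^5/3$, it follows that $np^3L\le C_1\alpha^3$ with $C_1$ absolute. So (i) fails. Then \eqref{mean2} gives $|t-m_s|\le C_2\alpha^2n^2p$ with $C_2$ depending only on $\delta$. For small $\alpha$ this contradicts (iii).

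\emph{Types $(s,0,0)$ with $\beta_\pi<1+1.5\alpha$.} Here $m(\theta)\ge t$ for $\beta\ge1+1.6\alpha$, so $s\ge cnp^2$ by \eqref{mean1}. Pass to $(s-1,\lceil(1-4\alpha)n\rceil,0)$. By \eqref{mv3} and \eqref{mv4}, this gains at least $(4\alpha(1+2\alpha-\beta)+o(1))nL$.

Let $\theta_2$ correspond to $\beta=1+1.8\alpha$. If $m(\theta_2)-t\ge4\alpha n^2p$, then the growth of $\Phi_\pi$ beyond $\theta_2$ makes up for the decrease of this gain, and $\pi$ is beaten. Otherwise $m$ increases by at most $4\alpha n^2p$ between $\beta=1+1.6\alpha$ and $\beta=1+1.7\alpha$. The spokes give
\begin{equation}\label{spokes}
m'(\theta)\ge sn^3p^{\beta+1+o(1)},
\end{equation}
so $s\le p^{-1.7\alpha+o(1)}$. Hence $np^3L\to0$, and (i) fails. Moreover, \eqref{mean2} gives $m(\theta_2)=m_s+o(n^2p)$. So $|t-m_s|\le5\alpha n^2p$, which contradicts (iii) for small $\alpha$.

Thus every type in $\cT$ that is not active is beaten, and Theorem \ref{theorem} is proved.\qed

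\section{Proof of Corollary \ref{cor}}
Condition (iii) holds, $\cT$ contains only types with $k=0$, and $np^3L\to0$. Put $\beta_0:=(1-a)/a\in(1,2)$, so that $s\asymp p^{1-\beta_0}$. For fixed $\beta>\beta_0$, \eqref{mean2} gives $m(\theta)=m_s+o(n^2p)$ for the type $(s,0,0)$. Hence
\[
\Phi_{(s,0,0)}(\theta)=C_n-(\beta x_0^2/2+o(1))nL
\]
with $C_n$ independent of $\theta$. As $m$ is increasing, the right side is a lower bound for all $\beta$. For fixed $\beta<\beta_0$, \eqref{spokes} shows that $\Phi_{(s,0,0)}(\theta)-C_n\gg nL$.

For a type $\pi=(s',d,0)$, put $u:=s'-s+(d/n)^2$. Adding up \eqref{mv3} and \eqref{mv4} and minimizing over $\beta$, we get for bounded $u$
\[
\frac{f(\pi)-C_n}{nL}=\frac12\min\Bigl(\beta_0(u-x_0^2),\frac{u-x_0^2}\alpha\Bigr)-\varphi(u)+o(1).
\]
For large $|u|$ the left side is at most $-c|u|$, as one sees by taking $\beta=1/\alpha$ or a fixed $\beta\in(\beta_0,2)$.

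The function of $u$ on the right is strictly convex between consecutive points of $\mathbb Z\cup\{x_0^2\}$. For small $\alpha$, its maximum is therefore attained only at $u=x_0^2$ or at $u=1$. The values there are $-x_0$ and $\beta_0(1-x_0^2)/2-1$. The first is the larger exactly when $x_0<2/\beta_0-1=(3a-1)/(1-a)$. By the bounds at the start of the proof of the upper bound, the types whose $u$ stays away from the maximizer have conditional probability $o(1)$. The claim now follows from Proposition \ref{cover}, since $\eta$ can be taken arbitrarily small.\qed

\end{document}
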